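\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Div}{\mathrm{div}_f}
\newcommand{\I}{\mathrm{i}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Stability of the FIK shrinkers in all dimensions]{Stability of the Feldman--Ilmanen--Knopf shrinkers\\ in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Feldman--Ilmanen--Knopf shrinking soliton, on $\cO(-k)\to\CP^{n-1}$ with $0<k<n$, is strictly linearly stable, and we find all nonnegative eigenvalues of its weighted Lichnerowicz Laplacian. This was known only for $n=2$. More generally, we give a necessary and sufficient condition for the linear stability of the Calabi shrinker over an arbitrary K\"ahler--Einstein Fano manifold. Every strictly stable Calabi shrinker models the first singularity of a $C^0$-open set of closed Ricci flows.

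The proof uses the gauge condition to make the eigenvalue equation triangular. Each block that involves the fibre direction is then excluded by an explicit supersolution.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Finite-time singularities of Ricci flow are modelled on shrinking solitons. A generic flow is expected to meet only those which are linearly stable in the sense of Cao--Hamilton--Ilmanen \cite{CHI}, and few of these are known. In this article we show that the whole family constructed by Feldman--Ilmanen--Knopf (FIK) in \cite{FIK} is stable. In particular, the blowdown of a $\CP^{n-1}$ with normal bundle $\cO(-1)$ is a stable singularity in every real dimension $2n\ge4$.

\subsection{Background and motivation}

\subsubsection{The blowdown soliton in dimension four}
Naff and Ozuch \cite{NO1} proved that the FIK shrinker on $\cO(-1)\to\CP^1$ is strictly linearly stable. Its nonlinear stability was then proved by Shin \cite{Shin}, who found a $C^{2,\alpha}$-open set of metrics forming this singularity, and by Kim and Ozuch \cite{KO}, who work in a $C^{14}$ topology and also describe the singular time slice. Kim and Ozuch observe that their argument applies to any linearly stable asymptotically conical shrinker, in any dimension. They also point out that the four-dimensional soliton is the only known example.

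\subsubsection{Higher dimensions}
The proof in \cite{NO1} rests on selfduality, on Wigner functions on $\mathbb S^3$, and on computer-assisted sign checks. There is also a geometric reason for caution when $n\ge3$. The zero section is then a $\CP^{n-1}$, which has neutral directions that are not gauge, and which is dynamically unstable \cite{Kro}. One has to decide in which direction the twisting of the bundle moves these eigenvalues. Corollary \ref{cor:quadric} shows that very similar shrinkers can be unstable.

\subsubsection{Earlier work on the method}
The link between the Lichnerowicz Laplacian of a K\"ahler metric and Dolbeault Laplacians goes back to Koiso \cite{Koi}. It was used by Hall--Murphy \cite{HM} and Naff--Ozuch \cite{NO2} to show that K\"ahler shrinkers with two independent harmonic $(1,1)$-forms are unstable, and in \cite{NO2,LT} to show that steady and expanding K\"ahler solitons are stable. The idea of finding components that satisfy decoupled equations comes from black hole theory \cite{Teu}; see \cite{AAD} for a Riemannian version. The same subject has a known analogue of Theorem \ref{thm:calabi}, in which only tensor modes of the base can be unstable \cite{GH,IK}. As in \cite{NO1}, we use Barta's method \cite{Bar} for the resulting ordinary differential equations.

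\subsection{Statement of the main results}

We normalize shrinkers by $\Ric+\nabla^2f=g$, so our eigenvalues are twice those of \cite{NO1}. Let $L_f=\Delta_f+2R$ be the weighted Lichnerowicz Laplacian. A shrinker is \emph{linearly stable} if the second variation of Perelman's entropy is nonpositive on $H^1_f$. It is \emph{strictly} linearly stable if, in addition, the second variation is negative on
\[
\cK=\{h\in H^1_f:\ \Div h=0,\ h\perp_{L^2_f}\Ric\}.
\]
The function $\tau$ and the constant $c>1$ below are defined in Section \ref{sec:soliton}, and $f=c\tau$. We denote by $z$ the coordinate on $(\mathbb C^n\setminus0)/\mathbb Z_k\subset\cO(-k)$.

\begin{theorem}\label{thm:main}
For all integers $0<k<n$, the FIK shrinker on $\cO(-k)\to\CP^{n-1}$ is strictly linearly stable. The nonnegative eigenvalues of $L_f$ are exactly:
\begin{itemize}
\item $2$, with eigenspace $\mathbb R\,\Ric$;
\item for $k=1$ only, $2-c\in(0,1)$, with the $2n$-dimensional eigenspace spanned by $\nabla^2\operatorname{Re}z_j$ and $\nabla^2\operatorname{Im}z_j$;
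\item $0$, with the $n^2$-dimensional eigenspace of tensors $\nabla^2\big(\tau\langle Az,z\rangle/|z|^2\big)$, $A$ Hermitian.
\end{itemize}
\end{theorem}

For $n=2$ we have $c=\sqrt2$, and we recover the theorem of \cite{NO1} without computer assistance.

The FIK construction works over any K\"ahler--Einstein Fano manifold $B$ \cite{DW,FW}. We call the resulting solitons \emph{Calabi shrinkers}. A tensor on such a shrinker is \emph{horizontal} if it vanishes whenever one argument is tangent to a fibre.

\begin{theorem}\label{thm:calabi}
On any Calabi shrinker, every eigentensor of $L_f$ in $\cK$ with nonnegative eigenvalue is horizontal. Linear stability, and strict linear stability, are equivalent to finitely many scalar inequalities involving the lowest eigenvalues of $B$ on twisted transverse traceless tensors. These inequalities are stated in Proposition \ref{prop:criterion}.
\end{theorem}

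Both alternatives occur over a single base, even when $b_2=1$.

\begin{corollary}\label{cor:quadric}
Let $Q^m\subset\CP^{m+1}$ be the smooth quadric. The Calabi shrinker on $\cO(-l)\to Q^m$ is strictly linearly stable if $4\le l<m$. It is linearly unstable if $l=2$ and $m\ge6$.
\end{corollary}

Finally, we pass from linear to dynamical stability.

\begin{theorem}\label{thm:dyn}
Let $(M,g,f)$ be a strictly linearly stable Calabi shrinker, for instance any FIK shrinker. Let $N$ be a closed manifold with an open subset diffeomorphic to $M$. There is a nonempty set of smooth metrics on $N$, open in the $C^0$ topology, whose Ricci flows $G(t)$, $t\in[0,T)$, behave as follows. One has $T<\infty$ and $|\Rm|\le C/(T-t)$, and there are embeddings $\Psi_t$ into $N$ of open sets exhausting $M$ such that
\[
\tfrac{1}{2(T-t)}\Psi_t^*G(t)\longrightarrow g\quad\text{in }C^\infty_{\rm loc}(M)\text{ as }t\to T.
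\]
\end{theorem}

For $k=1$ one may take $N=N_0\#\overline{\CP}{}^n$, with $N_0$ any closed $2n$-manifold. Once Theorem \ref{thm:main} is known, the method of \cite{KO} gives such a statement in a high-order topology, with finer information at the singular time. We include a short direct proof because it needs only $C^0$ closeness, which appears to be new even for $n=2$.

\subsection{Strategy of proof}

\subsubsection{Splitting the gauge condition}
The equation $\Div h=0$ couples the $J$-invariant and $J$-anti-invariant parts of $h$. We first show that this coupling disappears on eigenspaces with nonnegative eigenvalue.

\subsubsection{A triangular system}
Let $E$ be the Euler field of the fibres. If $\Div h=0$, then $h(E,\cdot)$ satisfies an equation without the horizontal part of $h$. We remove in turn the components with two vertical indices and with one. The delicate case is the scalar part of a $J$-invariant tensor, which contains the neutral directions of $\CP^{n-1}$. There we pass to $\I\partial\dbar h$ and obtain a cooperative $2\times2$ system. Every supersolution we use is a simple expression in the profile of the metric, valid for all $n$, $k$ and $B$.

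\subsection{Organization of the article}
Section \ref{sec:setup} describes the solitons and sets up the problem. Part \ref{part:lin} proves Theorems \ref{thm:main} and \ref{thm:calabi} and Corollary \ref{cor:quadric}. Part \ref{part:dyn} proves Theorem \ref{thm:dyn}. The curvature and Weitzenb\"ock formulas are collected in Appendix \ref{app}.

\section{The Calabi shrinkers and the linear stability problem}\label{sec:setup}

\subsection{The solitons}\label{sec:soliton}
Let $n=m+1\ge2$, and let $(B,\varpi)$ be a compact K\"ahler manifold of complex dimension $m$ with Ricci form $n\varpi$. Let $L\to B$ be a Hermitian holomorphic line bundle with curvature form $-k\varpi$, where $0<k<n$. The Fano index of $B$ is at most $n$ \cite{KoO}, so $k\ge1$. The FIK case is $B=\CP^m$, $L=\cO(-k)$.

Let $M$ be the total space of $L$, with fibre variable $\xi$. Put
\[
r=|\xi|^{1/k},\qquad \theta=\partial\log r^2,\qquad E=k\,\xi\partial_\xi,\qquad\text{so that}\quad\theta(E)=1,\quad \I\partial\bar\theta=-\I\dbar\theta=\varpi .
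\]
For $\tau\ge\tau_0:=n-k$ define
\begin{equation}\label{eq:F}
F=\frac1c-\sum_{j=1}^na_j\tau^{-j},\qquad a_1=\frac{n(c-1)}{c^2},\quad a_{j+1}=\frac{n-j}{c}\,a_j,\qquad \varphi=\tau F,\qquad u=1-cF,
\end{equation}
where $c>1$ is determined by $F(\tau_0)=0$. Make $\tau$ a function of $r$ through $d\tau=\varphi\,d\log r^2$. The Calabi shrinker \cite{FIK,DW,FW} is
\[
\omega=\tau\varpi+\varphi\,\I\theta\wedge\bar\theta,\qquad f=c\tau,\qquad \nabla f=c(E+\bar E).
\]
It is smooth and asymptotically conical, and $\tau-\tau_0$ is a smooth function of $|\xi|^2$ with a simple zero. We write $'=d/d\tau$, and a dot for $\varphi\,d/d\tau$. The soliton equation and two of its consequences read
\begin{equation}\label{eq:ode}
\varphi'=n-\tau-mF+c\varphi,\qquad \tau F'=n(1-F)-\tau u,\qquad -\varphi''=u+(m-c\tau)F'.
\end{equation}
In particular $\varphi'(\tau_0)=k$. Since all $a_j$ are positive,
\[
0\le F<1/c,\qquad F'>0,\qquad F''<0,\qquad \varphi'>1/c,\qquad\varphi''<0 .
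\]
Concavity gives $\varphi(n)>k\varphi'(n)$, while \eqref{eq:ode} gives $\varphi'(n)=(c-m/n)\varphi(n)$. Hence
\begin{equation}\label{eq:c}
1<c<m/n+1/k .
\end{equation}

\subsection{Setup for the stability problem}
We recall the following standard facts; see \cite{CZ,CM} and \cite[Section 2.2]{NO1}. The space $H^1_f$ is the sum of $\cK$, $\mathbb R\,\Ric$ and Lie derivatives of $g$. The last two summands are in the kernel of the second variation. On $\cK$, the second variation is a positive multiple of $\int(2R(h,h)-|\nabla h|^2)e^{-f}$. Moreover
\begin{equation}\label{eq:comm}
L_f\Ric=2\Ric,\qquad \Div\Ric=0,\qquad \Div L_f=(\Delta_f+1)\Div,\qquad L_f\Div^*=\Div^*(\Delta_f+1).
\end{equation}
Integration by parts with $\Delta_f\tau=2(n-\tau)$ and $|\nabla\tau|^2\le2\tau$ gives
\begin{equation}\label{eq:hardy}
\int\tau|v|^2e^{-f}\le C\|v\|^2_{H^1_f}.
\end{equation}
So $H^1_f\subset L^2_f$ is compact, and $\Delta_f$ and $L_f$ have discrete spectrum. Call a tensor \emph{tame} if it is smooth and it and each of its derivatives grow at most polynomially. Tame tensors can be integrated by parts freely.

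\begin{lemma}
Eigentensors of $\Delta_f$ and of $L_f$ in $L^2_f$ are tame.
\end{lemma}
\begin{proof}
Such a tensor $T$ satisfies $\Delta_f|T|\ge-C|T|$ weakly. For $p>C$ and $\tau\ge\tau_1$ large, $\Delta_f\tau^p\le-C\tau^p$. Choose $K$ with $|T|<K\tau^p$ on $\{\tau\le\tau_1\}$. Then $v=(|T|-K\tau^p)_+$ is supported in $\{\tau\ge\tau_1\}$ and satisfies $\|\nabla v\|^2\le C\|v\|^2$. By \eqref{eq:hardy}, $v=0$ if $\tau_1$ is large. Elliptic estimates on balls of radius $\tau^{-1/2}$ bound the derivatives.
\end{proof}

We complexify all tensors. A covariant tensor has \emph{type} $(p,q)$ if it has $p$ holomorphic and $q$ antiholomorphic indices. It has \emph{degree} $\ell$ if $\cL_{E-\bar E}T=\ell T$; then $\ell\in k\mathbb Z$. Both $\Delta_f$ and $L_f$ preserve type and degree. We use unitary frames $e_0=E/\sqrt\varphi,e_1,\dots,e_m$, with indices $0\le i,j\le m$ and $1\le a,b\le m$. Let
\[
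\Box''=-\nabla_i\nabla_{\bar i}+c\nabla_{\bar E},\qquad \Box'=-\nabla_{\bar i}\nabla_i+c\nabla_E,\qquad \cA=\Box''-R,\qquad s_\ell=1-\frac{c\ell}2 .
\]
The operators $\Box''$ and $\Box'$ are nonnegative on $L^2_f$. By \eqref{eq:W1}, in degree $\ell$ the equation $L_fh=\lambda h$ is equivalent to
\begin{equation}\label{eq:alpha}
\cA h=\alpha h,\qquad\text{where}\quad \alpha=\begin{cases}s_\ell-\lambda/2-1&\text{in type }(1,1),\\ s_\ell-\lambda/2&\text{in type }(2,0).\end{cases}
\end{equation}

\subsection{Gauge-fixing}

\begin{lemma}\label{lem:oneform}
Let $\beta\neq0$ be a $(1,0)$-form of degree $\ell$ in $L^2_f$ with $(\Delta_f+1)\beta=\lambda\beta$ and $\lambda\ge0$. Then one of the following holds:
\begin{enumerate}
\item $\beta$ is holomorphic, $\ell>0$ and $\lambda=2-c\ell$;
\item $\nabla_i\beta_j=0$ and $\ell=\lambda=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:W1}, $\Box'\beta=b'\beta$ and $\Box''\beta=b''\beta$, with $b'+b''=1-\lambda$ and $b'-b''=c\ell-1$. If $b''=0$ we get (1). If $b'=0$, then $0\le c\ell\le1$, and we get (2) because $ck>1$.

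Suppose that $b',b''>0$, so that both are less than $1$. We use \eqref{eq:W2}. The $(2,0)$-form $\partial\beta$ has $\Delta_{\partial,f}$-eigenvalue $b'+1<2$, so it vanishes. The $(0,1)$-form $\dbar\partial_f^*\beta$ has $\Delta_{\dbar,f}$-eigenvalue $b''<1$, so it vanishes. Hence $b''\partial^*_f\beta=\Delta_{\dbar,f}\partial^*_f\beta=0$. Thus $\Delta_{\partial,f}\beta=0$, which contradicts $b'+1>0$.
\end{proof}

\begin{definition}
A \emph{critical mode} is a nonzero $h\in\cK\otimes\mathbb C$, of type $(1,1)$ or $(2,0)$ and of degree $\ell\ge0$, with $L_fh=\lambda h$ for some $\lambda\ge0$.
\end{definition}

\begin{proposition}\label{prop:gauge}
For $\lambda\ge0$, the $\lambda$-eigenspace of $L_f$ is spanned by $\Div^*\ker(\Delta_f+1-\lambda)$, by $\Ric$ if $\lambda=2$, and by critical modes and their conjugates. In particular, the shrinker is strictly linearly stable if it has no critical mode, and linearly stable if it has none with $\lambda>0$.
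\end{proposition}
\begin{proof}
By \eqref{eq:comm}, the eigenspace is the orthogonal sum of $\Div^*\ker(\Delta_f+1-\lambda)$ and of its divergence-free elements. In Lemma \ref{lem:oneform}, $\Div^*\beta$ has type $(2,0)$ in case (1) and type $(1,1)$ in case (2). So the first summand splits by type and degree, and therefore so does the second. After conjugating, we may assume that the type is $(2,0)$, or that it is $(1,1)$ with $\ell\ge0$. In type $(2,0)$, \eqref{eq:W3} gives $\alpha\ge1-c\ell$, that is $\lambda\le c\ell$. So $\ell\ge0$ in this case too. The last sentence follows by expanding an element of $\cK$ in eigentensors.
\end{proof}

\subsection{Separation of variables}
Let $\ell=jk\ge0$. A tensor on $B$ with values in $L^{-j}$ will be called \emph{twisted}. We identify it with a horizontal tensor $T_0$ on $M$ satisfying $\cL_ET_0=\ell T_0$ and $\cL_{\bar E}T_0=0$. A smooth horizontal tensor $T$ of degree $\ell$ is then a family $T_\tau$ of twisted tensors, and
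\[
|T|^2=r^{2\ell}\tau^{-p-q}|T_\tau|^2_B .
\]
Let $D$ be the Chern connection on twisted tensors. Let $\Box''_B=-D_aD_{\bar a}$, $\Box'_B=-D_{\bar a}D_a$ and $\cA_B=\Box_B''-R_B$.

A smooth function of weight $j$ on $\mathbb C$ is $\xi^j$, or $\bar\xi^{-j}$ if $j<0$, times a smooth function of $|\xi|^2$. Hence $T_\tau$ is smooth up to $\tau_0$. More generally:
\begin{equation}\label{eq:order}
\parbox{0.85\textwidth}{If a smooth tensor of degree $jk\geq0$ is contracted $p$ times with $E$ and $q$ times with $\bar E$, the horizontal part of the result vanishes at $\tau_0$ to order at least $\max(q,p-j)$.}
\end{equation}
Put $\cD=-\varphi\,\partial_\tau^2-(n+\ell-\tau)\partial_\tau$.

\begin{lemma}\label{lem:sep}
If $T$ is horizontal of type $(p,q)$, $q\le1$, then $\nabla_{\bar E}T=\varphi T'-qFT$, and the horizontal part of $\Box''T$ is
\[
\cD T+(p+q)F\,T'+\frac1\tau\Big(\Box''_B+q(n+\ell-\tau-pF)\Big)T .
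\]
\end{lemma}
\begin{proof}
The first formula follows from \eqref{eq:nablaE}. The horizontal part of $\nabla_{\bar a}T$ is $\tau^{-1/2}D_{\bar a}T$. By \eqref{eq:nablaE}, the remaining part contributes $qF|T|^2/\tau$ to $\sum_a|\nabla_{\bar a}T|^2$. So the quadratic form of $\Box''$ on horizontal tensors is a constant times
\[
\int\Big(\frac{\|\varphi T'-qFT\|_B^2}{\varphi}+\frac{\langle\Box''_BT,T\rangle_B+qF\|T\|_B^2}{\tau}\Big)\Omega\,d\tau,\qquad \Omega=r^{2\ell}\tau^{m-p-q}e^{-c\tau}.
\]
Integrate by parts, using $(\varphi\Omega)'=(n+\ell-\tau-(p+q)F)\Omega$.
\end{proof}

The next lemma is the source of all the decoupling.

\begin{lemma}\label{lem:contract}
Let $T$ be a tensor whose first index is holomorphic, and suppose that $\nabla_{\bar i}T_{i\bullet}=c\,T(E,\bullet)$. Then, away from the zero section,
\[
(\Box''T)(E,\bullet)=\Big(\Box''+\frac{F'}F\nabla_{\bar E}+cF\Big)\big(T(E,\bullet)\big).
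\]
\end{lemma}
\begin{proof}
Let $\beta=T(E,\bullet)$. Since $E$ is holomorphic, $\nabla_{\bar j}\beta=(\nabla_{\bar j}T)(E,\bullet)$. So $(\Box''T)(E,\bullet)-\Box''\beta=(\nabla_{\bar j}T)(\nabla_jE,\bullet)$. By \eqref{eq:nablaE}, this equals
\[
F\,\nabla_{\bar j}T_{j\bullet}+\tau F'\,\nabla_{\bar0}T_{0\bullet}=cF\beta+\frac{\tau F'}{\varphi}\nabla_{\bar E}\beta.\qedhere
\]
\end{proof}

Divergence-free tensors of type $(1,1)$ or $(2,0)$ satisfy the hypothesis of Lemma \ref{lem:contract}. We will analyse the resulting ordinary differential equations with the following form of Barta's method.

\begin{lemma}\label{lem:barta}
Let $v=(v_i)$ be finitely many smooth functions on $[\tau_0,\infty)$, of polynomial growth, with
\[
-\varphi v_i''-b_iv_i'+\sum\nolimits_jc_{ij}v_j=0 .
\]
Suppose that $b_i+\tau$ and $c_{ij}$ are real, continuous and bounded, that $b_i(\tau_0)\ge0$, that $c_{ij}\le0$ for $i\ne j$, and that $\sum_jc_{ij}>0$ on $[\tau_0,\infty)$. Then $v=0$.
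\end{lemma}
\begin{proof}
We may assume that $v$ is real. Take $p\geq1$ larger than the order of growth of $v$. For $K$ large, the vector with all entries equal to $\Psi=K+\tau^p$ is a strict supersolution. If $\sigma=\max_{i,\tau}v_i/\Psi$ is positive, then $w_j=\sigma\Psi-v_j\geq0$ is a strict supersolution, and some $w_i$ vanishes at some point. At that point $-\varphi w_i''-b_iw_i'\le0$, even if the point is $\tau_0$, and $\sum_jc_{ij}w_j\le0$. This is a contradiction, so $v\le0$. The same applies to $-v$.
\end{proof}

To \emph{test} a system $\mathcal S\psi=\alpha\psi$ with $\zeta=(\zeta_i)$ means to apply Lemma \ref{lem:barta} to $v_i=\psi_i/\zeta_i$. This adds $2\varphi\zeta_i'/\zeta_i$ to $b_i$, and the row sums become $(\mathcal S\zeta)_i/\zeta_i-\alpha$. Our test functions will be multiples of $1,\tau,\varphi,F,F^2$ and $1-F$. For these, $\varphi\zeta'/\zeta$ is bounded, and at $\tau_0$ it equals $k$ times the order of vanishing of $\zeta$.

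\part{Linear stability}\label{part:lin}

In Sections \ref{sec:inv} and \ref{sec:anti}, $h$ is a critical mode on an arbitrary Calabi shrinker. We will use the operator
\[
\cD_1=\cD+\varphi'\partial_\tau=-\varphi\,\partial_\tau^2-(\ell+mF-c\varphi)\partial_\tau .
\]
Since $\varphi F''=F(\varphi''-2F')$, the last equation of \eqref{eq:ode} gives
\begin{equation}\label{eq:D1F}
\cD_1F=(2F'+u)F-\ell F'.
\end{equation}

\section{The $J$-invariant case}\label{sec:inv}

Here $h$ has type $(1,1)$, so $\alpha\le0$ by \eqref{eq:alpha}. Let $\gamma$ be the corresponding $(1,1)$-form and $\rho$ the Ricci form. By \eqref{eq:W2},
\begin{equation}\label{eq:gamma}
\Delta_{\dbar,f}\gamma=(\alpha+1)\gamma,\qquad\partial_f^*\gamma=\dbar_f^*\gamma=0,\qquad\gamma\perp\rho .
\end{equation}

\subsection{The scalar part}

\begin{proposition}\label{prop:scalar}
We have $h_{0\bar0}=0$ and $h_{a\bar a}=0$.
\end{proposition}

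\begin{proof}
Let $Y\ne0$ be a twisted function of degree $\ell$ with $\Box''_BY=\mu Y$. By \eqref{eq:WB} applied to $\dbar Y$, either $\mu=0$ or $\mu\ge n+\ell$. Write
\[
\partial Y=D'Y+\ell Y\theta,\qquad \I\partial\dbar Y=\sigma+\ell\,\I\theta\wedge\dbar Y,
\]
with $D'Y$ and $\sigma$ horizontal. Then $\Lambda_B\sigma=-\mu Y$, where $\Lambda_B$ is contraction with $\varpi$. We omit wedge signs from now on.

\emph{Step 1: projection.} Let $\mathcal F_Y$ be the space of forms spanned, over functions of $\tau$, by the products of one of $Y,\partial Y,\dbar Y,\partial\dbar Y$ with a monomial in $\varpi,\theta,\bar\theta$. It is preserved by $\partial$, $\dbar$, $\iota_E$, $\iota_{\bar E}$ and the contraction $\Lambda$ with $\omega$. By the K\"ahler identities it is also preserved by $\partial_f^*$ and $\dbar_f^*$. So the orthogonal projection onto $\mathcal F_Y$, taken on each level set of $\tau$, commutes with $\partial,\dbar,\partial^*_f,\dbar^*_f$. The projection $\gamma_Y$ of $\gamma$ therefore satisfies the equations in \eqref{eq:gamma}. It suffices to prove that $\gamma_Y=0$ for every $Y$, since $\mathcal F_Y$ contains $Y\varpi$ and $Y\I\theta\bar\theta$. Write
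\[
\gamma_Y=x_1Y\varpi+x_2\,\I\partial\dbar Y+x_3\,\I\theta\,\dbar Y+x_4\,\I\partial Y\bar\theta+x_5Y\I\theta\bar\theta .
\]
The $x_i$ are smooth up to $\tau_0$, and they and their derivatives grow polynomially. By \eqref{eq:order}, $x_4$ and $x_5$ vanish at $\tau_0$, and so does $x_3$ if $\ell=0$. Define
\[
P=x_1+\dot x_2-x_3-x_4,\qquad Q=\dot x_1-x_5,\qquad\text{so that }Q(\tau_0)=0 .
\]
For $y=y(\tau)$, the forms $\dbar(-\I y\,\partial Y)$, $\dbar(-\I yY\theta)$, $\partial(\I y\,\dbar Y)$ and $\partial(\I yY\bar\theta)$ have coefficients
\[
(0,y,0,\dot y,0),\qquad(y,0,y,0,\dot y),\qquad(0,y,\dot y,0,0),\qquad(y,0,0,y,\dot y).
\]
Thus $P$ and $Q$ vanish on the $(1,1)$-forms in $\partial\mathcal F_Y+\dbar\mathcal F_Y$. Conversely, if $P=Q=0$, then
\begin{equation}\label{eq:exact}
\gamma_Y=\dbar\big(-\I x_2\,\partial Y-\I x_3Y\theta\big)+\partial\big(\I(x_4-\dot x_2)Y\bar\theta\big).
\end{equation}
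In general, therefore, $\gamma_Y$ agrees with $-P\,\I\theta\,\dbar Y-QY\I\theta\bar\theta$ modulo $\partial\mathcal F_Y+\dbar\mathcal F_Y$. Differentiating this form, we find that $\Xi=\I\partial\dbar\gamma_Y$ is
\begin{equation}\label{eq:Xi}
\begin{aligned}
\Xi={}&QY\varpi^2+P\sigma\varpi+(Q+\ell P)\,\I\theta\,\dbar Y\varpi+Q\,\I D'Y\bar\theta\varpi\\
&+(\dot Q+\ell Q)Y\I\theta\bar\theta\varpi+(\dot P-Q)\,\sigma\,\I\theta\bar\theta .
\end{aligned}
\end{equation}

\emph{Step 2: the system for $m\ge2$.} By \eqref{eq:WB}, $\|\sigma\|^2=\mu(\mu+(m-1)\ell)\|Y\|^2$ and $\|D'Y\|^2=(\mu+m\ell)\|Y\|^2$. If $\mu>0$, then $\sigma$ is not a multiple of $Y\varpi$, so all the $x_i$ are uniquely determined. If $\mu=0$, then $x_1$, $x_5$ and $Q$ are still uniquely determined.

For a horizontal form $\eta$ we have $\Lambda_B(\varpi\eta)=(m-\deg\eta)\eta+\varpi\Lambda_B\eta$. Also $\Lambda$ acts as $\tau^{-1}\Lambda_B$ on the horizontal factors and sends $\I\theta\bar\theta$ to $1/\varphi$. So $\Lambda\Xi$ has coefficients
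\begin{align*}
z_1&=\frac{2(m-1)Q-\mu P}\tau+Q'+\frac{\ell Q}\varphi,& z_2&=\frac{(m-2)P}\tau+P'-\frac Q\varphi,\\
z_3&=\frac{(m-1)(Q+\ell P)}\tau-\ell z_2,& z_4&=\frac{(m-1)Q}\tau,\\
z_5&=mFQ'-\mu FP'+\frac{(\mu+\ell)Q}\tau .
\end{align*}
The identity $\dbar^*=-\I[\Lambda,\partial]$ shows that $\Delta_{\dbar,f}\gamma_Y=-\Lambda\Xi+c\,\cL_{\bar E}\gamma_Y$ modulo $\partial\mathcal F_Y+\dbar\mathcal F_Y$. Here $\cL_{\bar E}$ replaces each $x_i$ by $\dot x_i$. Hence
\[
(\alpha+1)P=-(z_1+\dot z_2-z_3-z_4)+c\dot P,\qquad(\alpha+1)Q=-(\dot z_1-z_5)+c\dot Q .
\]
Expanding, we obtain
\begin{align}
\cD_1P+2FP'+\frac{\mu+\ell+(m-2)F}\tau\,P-\frac{\varphi'}\varphi\,Q&=(\alpha+1)P,\label{eq:P}\\
\cD_1Q+2FQ'+\Big(\frac{\mu+\ell+2(m-1)F}\tau+\ell\frac{\varphi'}\varphi\Big)Q-\frac{\mu F}\tau\,P&=(\alpha+1)Q.\label{eq:Q}
\end{align}
When $\mu=0$ we keep only \eqref{eq:Q}, which then does not involve $P$.

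The off-diagonal coefficients are nonpositive. By \eqref{eq:ode}, at $(P,Q)=(\tau,\varphi)$ the two left-hand sides equal
\[
\tau+(\mu-n+mF)\qquad\text{and}\qquad\varphi+F\big(2\varphi'+(m-2)F+\ell\big).
\]
Test with $(\tau,(1-\epsilon)\varphi)$. The row sums are
\[
\frac{\mu-n+mF+\epsilon\varphi'}{\tau}-\alpha\qquad\text{and}\qquad\frac1\tau\Big(2\varphi'+(m-2)F+\ell-\frac{\epsilon\mu}{1-\epsilon}\Big)-\alpha .
\]
For small $\epsilon>0$ the second is positive, and so is the first if $\mu\geq n$. We conclude that $Q=0$, and that $P=0$ if $\mu>0$.

\emph{Step 3: the case $m=1$.} Now $\Xi=\psi\,\omega^2$ is tame and $\Delta_{\dbar,f}\Xi=(\alpha+1)\Xi$. This reads
\[
\Box''\psi+c(\varphi'+F)\psi=(\alpha+1)\psi .
\]
The function $\varphi'+F=2/c-a_1/\tau$ is increasing, so $c(\varphi'+F)\ge ck>1$. Hence $\Xi=0$. Since $\sigma=-\mu Y\varpi$, \eqref{eq:Xi} gives $\dot Q+\ell Q=\mu(\dot P-Q)$.

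If $\mu=0$, then $r^{2\ell}Q$ is constant, so $Q=0$. If $\mu>0$, adding $(\mu y,y,-\ell y,0,0)$ to the coefficients does not change $\gamma_Y$. It adds $\mu\dot y$ to $Q$ and $(\mu+\ell)y+\dot y$ to $P$. Choose $y$ so that $Q=0$. Then $P$ is constant, and we choose the constant of integration so that $P=0$.

\emph{Step 4: conclusion.} If $\mu=0$, then $x_2$ and $x_3$ are arbitrary, and we take $x_2=0$ and $x_3=x_1-x_4$. So \eqref{eq:exact} holds in all cases. Unless $\mu=\ell=0$, the two $1$-forms in \eqref{eq:exact} are smooth on $M$ and tame. Pairing with $\gamma_Y$ and using \eqref{eq:gamma} gives $\gamma_Y=0$.

If $\mu=\ell=0$, take $Y=1$ and $x_4=0$. The form $\rho=\omega-c\,\I\partial\dbar\tau$ lies in $\mathcal F_1$ and has $Q=0$ and $x_1(\tau_0)=\tau_0\ne0$. After subtracting a multiple of $\rho$ from $\gamma_Y$, the $1$-forms in \eqref{eq:exact} are again smooth and tame. Since $\gamma_Y\perp\rho$, we conclude as before.
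\end{proof}

\subsection{The mixed part}

\begin{proposition}\label{prop:mixed}
A critical mode of type $(1,1)$ is horizontal and traceless.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:scalar}, $\beta=h(E,\cdot)$ is a horizontal $(0,1)$-form. By Lemma \ref{lem:contract} and \eqref{eq:Rh},
\begin{equation}\label{eq:mixed}
\Box''\beta+\frac{F'}F\nabla_{\bar E}\beta+(cF+F')\beta\quad\text{has horizontal part}\quad\alpha\beta .
\end{equation}
Let $\psi(\tau)$ be the coefficient of $\beta$ along an eigenform of $\Box''_B$ with eigenvalue $\mu\ge0$. Lemma \ref{lem:sep} gives
\[
\cD_1\psi+\Big(\frac{\mu+n+\ell}\tau-u\Big)\psi=\alpha\psi .
\]
Since $n/\tau-u=F'+nF/\tau>0$, testing with $1$ gives $\psi=0$.

Next let $\beta=h(\cdot,\bar E)$, a horizontal $(1,0)$-form. The conjugate of $h$ has degree $-\ell$ and $\cA$-eigenvalue $\alpha+c\ell$. Apply \eqref{eq:mixed} to it and conjugate back. On $\beta$ we have $\Box'=\Box''+c\ell-1$ and $\nabla_E=\nabla_{\bar E}+\ell-F$. So the coefficients of $\beta$ satisfy
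\[
\cD_1\psi+\Big(\frac\mu\tau+\ell\frac{F'}F-u\Big)\psi=\alpha\psi .
\]
By \eqref{eq:order}, $\psi/F$ is smooth. Test with $F$. By \eqref{eq:D1F}, the row sum is $2F'+\mu/\tau-\alpha>0$. So $\psi=0$.
\end{proof}

\section{The $J$-anti-invariant case}\label{sec:anti}

Here $h$ has type $(2,0)$, so $\alpha\le s_\ell$. Put $\beta=h(E,\cdot)$ and $A=h(E,E)$. Since $E$ is holomorphic and $\Div h=0$, we have $\nabla_{\bar j}\beta_j=cA$. So Lemma \ref{lem:contract} applies to both $h$ and $\beta$.

\subsection{The scalar part}

\begin{proposition}\label{prop:A}
We have $A=0$.
\end{proposition}
\begin{proof}
Applying Lemma \ref{lem:contract} twice and using \eqref{eq:Rh}, we get
\[
\Box''A+2\frac{F'}F\bar EA+(2cF-\varphi'')A=\alpha A .
\]
So the coefficient $\psi$ of $A$ along an eigenfunction of $\Box''_B$ satisfies
\[
\mathcal H\psi+\frac\mu\tau\psi=\alpha\psi,\qquad\mathcal H=\cD+2\tau F'\partial_\tau+2cF-\varphi'',\qquad \mu\ge0 .
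\]
The coefficient $b$ of Lemma \ref{lem:barta} equals $\ell-k$ at $\tau_0$. By \eqref{eq:ode} and \eqref{eq:D1F},
\[
\mathcal HF=2F+(n-\ell-\tau)F',\qquad\text{and, if }\ell=0,\qquad\mathcal H(F^2)=(2+2F'-\varphi'')F^2 .
\]
There are three cases.
\begin{itemize}
\item If $\ell\ge2k$, then $\alpha<0$ and we test with $1$.
\item If $\ell=k$, then $\alpha<1$, and $\psi/F$ is smooth by \eqref{eq:order}. We test with $F$. By concavity, $\mathcal HF/F=2-(\tau-\tau_0)F'/F\ge1$.
\item If $\ell=0$, then $\alpha\le1$, and $\psi/F^2$ is smooth by \eqref{eq:order}. We test with $F^2$.
\end{itemize}
In each case $\psi=0$.
\end{proof}

\subsection{The mixed part}

\begin{proposition}\label{prop:anti}
A critical mode of type $(2,0)$ is horizontal.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:A}, $\beta$ is horizontal and $D_{\bar a}\beta_a=0$. By \eqref{eq:WB}, $\Box''_B$ differs from $\Delta_\partial$ by a constant on twisted $(1,0)$-forms. So we can expand $\beta$ in $\partial$-coclosed eigenforms of $\Box''_B$.

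Let $\beta_0$ be such a form, of unit norm and with eigenvalue $\mu$. Put $\nu=\|D_a\beta_{0,b}\|^2=\mu+m\ell-n$. Then
\[
\nu+n-\ell=\langle\Delta_\partial\beta_0,\beta_0\rangle=\tfrac12\|D_a\beta_{0,b}-D_b\beta_{0,a}\|^2\le2\nu .
\]
Thus $\nu\ge n-\ell$, that is, $\mu\ge n(2-\ell)$.

By Lemmas \ref{lem:sep} and \ref{lem:contract} and by \eqref{eq:Rh}, the coefficient $\psi$ of $\beta$ along $\beta_0$ satisfies
\[
\cD_1\psi+\Big(\frac\mu\tau+cF-2F'\Big)\psi=\alpha\psi .
\]
This potential can be negative near the zero section. However, \eqref{eq:D1F} gives
\[
(\cD_1+cF-2F')(1-F)=(\ell-2)F'+(c-1)F .
\]
We test with $1-F$. If $\ell\ge2$, the right-hand side is nonnegative and $\alpha<0$, so the row sum is positive. If $\ell<2$, we use $\mu(1-F)/\tau\ge(2-\ell)(F'+u)$ and $1-F=u+(c-1)F$. The row sum, multiplied by $1-F$, is then at least
\[
(2-\ell)u+(c-1)F-s_\ell(1-F)=\Big(1-\ell+\frac{c\ell}2\Big)u+\frac{c\ell}2(c-1)F>0 .
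\]
So $\psi=0$ in both cases.
\end{proof}

\section{Horizontal modes and the proofs of the linear theorems}

\subsection{The stability criterion}
Call a twisted symmetric tensor \emph{transverse traceless} (TT) in either of the following cases:
\begin{itemize}
\item it has type $(2,0)$ and $D_{\bar a}T_{ab}=0$;
\item it has type $(1,1)$ and $T_{a\bar a}=D_{\bar a}T_{a\bar b}=D_bT_{a\bar b}=0$.
\end{itemize}
By \eqref{eq:WB}, $\cA_B$ preserves TT tensors. For each of the two types and each $\ell\in\{0,k,2k,\dots\}$ admitting a nonzero TT tensor, define $\mu$ and $\varepsilon$ as follows:
\begin{align*}
\text{type }(1,1):&\quad\varepsilon=0,\quad\mu=\text{least eigenvalue of }\Delta_{\dbar}=\cA_B+n+\ell\text{ on TT tensors};\\
\text{type }(2,0):&\quad\varepsilon=2,\quad\mu=\text{least eigenvalue of }\cA_B\text{ on TT tensors}.
\end{align*}
With $\Omega=r^{2\ell}\tau^{m-2}e^{-c\tau}$, let
\[
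\kappa=\inf_{\psi\in C_c^\infty[\tau_0,\infty)}\frac{\int\big(\varphi(\psi')^2+\frac{\mu-\varepsilon F}\tau\psi^2\big)\Omega\,d\tau}{\int\psi^2\,\Omega\,d\tau}.
\]
This is the first eigenvalue of $\mathcal S=\cD+2F\partial_\tau+(\mu-\varepsilon F)/\tau$.

\begin{proposition}\label{prop:criterion}
A Calabi shrinker is linearly stable if and only if $\kappa\ge s_\ell$ for both types and all $\ell$. It is strictly linearly stable if and only if all these inequalities are strict. For large $\ell$ they are automatically strict.
\end{proposition}
\begin{proof}
Let $h$ be horizontal of degree $\ell$, and either of type $(2,0)$ or traceless of type $(1,1)$. It is pointwise orthogonal to $\Ric$. By \eqref{eq:nablaE}, $\Div h=0$ if and only if every $h_\tau$ is TT.

Let $T_0$ be a TT eigentensor with eigenvalue $\mu$. By Lemma \ref{lem:sep}, \eqref{eq:Rh} and \eqref{eq:alpha}, the horizontal part of $L_f(\psi T_0)$ is $2(s_\ell\psi-\mathcal S\psi)T_0$. Take $\psi$ to be the first eigenfunction of $\mathcal S$, which exists because $H^1_f\subset L^2_f$ is compact. We obtain an element of $\cK\otimes\mathbb C$ with Rayleigh quotient $2(s_\ell-\kappa)$. So the conditions are necessary.

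Conversely, let $h$ be a critical mode. By Propositions \ref{prop:mixed} and \ref{prop:anti}, it has a nonzero coefficient along some TT eigentensor, whose eigenvalue is at least $\mu$. The same computation gives $\kappa\le s_\ell-\lambda/2$. Now apply Proposition \ref{prop:gauge}.

Finally, $\mu$ and hence $\kappa$ are bounded below independently of $\ell$, while $s_\ell\to-\infty$.
\end{proof}

Together with Propositions \ref{prop:gauge}, \ref{prop:mixed} and \ref{prop:anti}, this proves Theorem \ref{thm:calabi}. To apply the criterion, we use
\[
(\mathcal S-s)\tau^s=\big(\mu-s(n+\ell)+(3s-s^2-\varepsilon)F\big)\tau^{s-1}.
\]
Pair this identity with the positive first eigenfunction. If the bracket has a fixed sign and is not identically zero, then $\kappa-s$ has that sign. Taking $s=1$ and $s=s_\ell$, and using $0\leq F<1/c$, gives the following.

\begin{lemma}\label{lem:explicit}
\begin{enumerate}
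\item In type $(1,1)$, $\kappa>s_\ell$ if $\mu\ge n+\ell$. In type $(2,0)$, $\kappa>s_\ell$ if $\mu>n+\ell$.
\item In type $(2,0)$ with $\ell>0$, $\kappa<s_\ell$ if $\mu\le s_\ell(n+\ell)$.
\item In type $(2,0)$ with $\ell>0$, $\kappa>s_\ell$ if $\mu\ge s_\ell(n+\ell)+\frac\ell2\big(1+\frac{c\ell}2\big)$.
\end{enumerate}
\end{lemma}

We also need lower bounds for $\mu$. Suppose that $R_B\le K_1$ on traceless tensors of type $(1,1)$ and that $R_B\le K_2$ on symmetric tensors of type $(2,0)$. Then
\begin{equation}\label{eq:mu}
\mu\ge2(n+\ell-K_1)\ \text{ in type }(1,1),\qquad\mu\ge\max(0,2n-m\ell)-K_2\ \text{ in type }(2,0).
\end{equation}
For the first bound, let $T$ be a unit TT eigentensor and $\nu=\|D_{\bar a}T\|^2$. Then $\nu+n+\ell-K_1\le\mu=\|\dbar T\|^2\le2\nu$, so $\nu\ge n+\ell-K_1$ and the bound follows. The second bound follows from $\Box''_B=\Box'_B+2n-m\ell$.

\subsection{Proof of Theorem \ref{thm:main}}
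On $\CP^m$ we have $R^B_{a\bar ba'\bar b'}=\delta_{ab}\delta_{a'b'}+\delta_{ab'}\delta_{a'b}$, so $K_1=1$ and $K_2=-2$. We check the criterion using \eqref{eq:mu}.
\begin{itemize}
\item In type $(1,1)$, $\mu\ge2(n+\ell-1)\ge n+\ell$, and Lemma \ref{lem:explicit}(1) applies.
\item In type $(2,0)$ with $\ell\le1$, $\mu\ge2n-m\ell+2>n+\ell$, and Lemma \ref{lem:explicit}(1) applies.
\item In type $(2,0)$ with $\ell\ge2$, $\mu\ge2>2F$, so $\kappa>0>s_\ell$.
\end{itemize}
So the shrinker is strictly linearly stable.

By Proposition \ref{prop:gauge}, the nonnegative eigenvalues other than that of $\Ric$ come from the forms in Lemma \ref{lem:oneform}. In case (1) we need $0<c\ell\le2$. By \eqref{eq:c}, this holds exactly when $\ell=k=1$, and then $c<2$. By Hartogs' theorem, the holomorphic $1$-forms of degree $1$ are spanned by the $dz_j$.

In case (2), $\bar\beta$ is dual to a holomorphic vector field of degree $0$. By Hartogs' theorem, this field is linear in $z$. The skew-Hermitian linear fields are Killing. The Hermitian ones are, up to a constant factor, the gradients of the moment maps $\tau\langle Az,z\rangle/|z|^2$.

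All these forms are tame, and by \eqref{eq:W1} they have the stated eigenvalues. The eigenvalues $1-c\varphi'$ and $u$ of $\Ric$ never vanish, so there is no nonzero parallel vector field. The Hessians listed in the theorem therefore span spaces of the stated dimensions. \qed

\subsection{Proof of Corollary \ref{cor:quadric}}
Here $k=ln/m$. The holomorphic conformal structure of $Q^m$ is a parallel section $T_0$ of $S^2\Lambda^{1,0}\otimes\cO(2)$. In a unitary frame where $T_0$ is the identity matrix,
\[
R^B_{a\bar ba'\bar b'}=\tfrac nm\big(\delta_{ab}\delta_{a'b'}+\delta_{ab'}\delta_{a'b}-\delta_{aa'}\delta_{bb'}\big).
\]
So $K_1=2n/m$, and $K_2=n(m-2)/m$ is attained at $T_0$.

Let $l=2$ and $m\ge6$. Then $T_0$ is TT of degree $\ell=k=2n/m$, so $\mu=-K_2$. By \eqref{eq:c}, $c<3m/(2n)$, so $s_\ell>-\frac12$. Hence $s_\ell(n+\ell)>-n(m+2)/(2m)\ge\mu$. Lemma \ref{lem:explicit}(2) gives instability.

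Let $4\le l<m$. By \eqref{eq:mu}, Lemma \ref{lem:explicit}(1) covers type $(1,1)$, and it covers type $(2,0)$ with $\ell=0$. In type $(2,0)$ with $\ell\ge4n/m$, the threshold in Lemma \ref{lem:explicit}(3) is at most $n+\frac32\ell-\frac12n\ell-\frac14\ell^2$, because $c>1$. This expression decreases in $\ell$. At $\ell=4n/m$ it equals $-n+4n/m-4n^2/m^2$, which is less than $-K_2\le\mu$. \qed

\part{Dynamical stability}\label{part:dyn}

\section{Proof of Theorem \ref{thm:dyn}}

We combine a localized $L^2_f$ estimate with a pointwise barrier on the conical end, as in Stolarski \cite{Sto} and in \cite{Shin,KO}. The gauge and the scale are corrected at discrete times.

\subsection{The background metric}
Let $\Phi_s$ be the flow of $\nabla f$, and relate $t<0$ to $s$ by $2|t|=e^{-2s}$. The Ricci flow $g(t)=e^{-2s}\Phi_s^*g$ and the function $|t|\,\tau\circ\Phi_s$ extend smoothly to $t=0$ away from the zero section, and the limits are positive \cite{FIK}; this can be read off from \eqref{eq:F}. Also $|\Rm_g|\le C/\tau$.

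Identify an open subset of $N$ with $\{r<4\}$. Use a cutoff to glue $g(t)$ on $\{r\le3\}$ to a fixed metric on $N$. Call the result $\bar G(t)$, $t\in[-1,0)$. The error $\mathcal E=\partial_t\bar G+2\Ric(\bar G)$ vanishes on $\{r\le3\}$ and is bounded with all its derivatives.

We will show that the conclusion of the theorem holds for every smooth metric $G_0$ with $|G_0-\bar G(t_0)|_{\bar G(t_0)}<\epsilon$, provided $\epsilon$ and $|t_0|$ are small. Constants are chosen in the order $\delta$, $\epsilon_1$, and then $\epsilon$ and $t_0$, with $|t_0|\le\epsilon_1^2$.

Let $t_j=e^{-2j}t_0$, with corresponding times $s_j=s_0+j$. Suppose that we have a metric $G_j$ with $|G_j-\bar G(t_j)|\le\epsilon_1$. Let $G=\bar G+h$ be the Ricci--DeTurck flow with background $\bar G$ that starts from $G_j$ at time $t_j$. Then \cite{Shi}
\[
\partial_th=G^{ab}\bar\nabla_a\bar\nabla_bh+\overline{\Rm}*h+\bar\nabla h*\bar\nabla h-\mathcal E ,
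\]
where the indices are now real. While $|h|$ is small, $w=|h|^2$ satisfies
\begin{equation}\label{eq:w}
\partial_tw\le G^{ab}\bar\nabla_a\bar\nabla_bw-|\bar\nabla h|^2+C_0|\overline{\Rm}|\,w+C_0 .
\end{equation}
We apply the maximum principle and the standard interior estimates for $C^0$-small solutions \cite{Sim}, \cite[Appendix A]{BK}. They show that the flow exists for $s\in[s_j,s_j+2]$, with
\begin{equation}\label{eq:smooth}
|h|\le C\epsilon_1,\qquad|\bar\nabla^ih|\le C_i(t-t_j)^{-i/2}.
\end{equation}
Integrating \eqref{eq:w} over $N$ gives $\iint|\bar\nabla h|^2\le C$ on this time interval.

\subsection{The weighted estimate}
Let $\chi$ be a cutoff that is supported in $\{r<3\}$ and equals $1$ on $\{r\le2\}$. Put
\[
\tilde h=e^{2s}(\Phi_s)_*h,\qquad H=e^{2s}(\Phi_s)_*(\chi h),\qquad e_j=\|H(s_j)\|+|t_j|,
\]
where $\|\cdot\|$ is the $L^2_f$ norm. Then
\[
\partial_sH=L_fH+\nabla_a(K^{ab}\nabla_bH)+\mathcal Q+\mathcal R,\qquad|K|\le C\epsilon_1,\quad|\mathcal Q|\le C(|H|^2+|\nabla H|^2).
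\]
The cutoff term $\mathcal R$ is supported in $\{f\ge e^{2s}/C\}$, and $|\mathcal R|\le C(1+|\nabla\tilde h|^2)$. Hence $\iint|\mathcal R|e^{-f}\le|t_j|^2$ if $|t_0|$ is small.

Pair the equation with $H$, and use \eqref{eq:hardy} for the term containing $\nabla f$. This gives
\begin{equation}\label{eq:energy}
\sup_{[s_j,s_j+2]}\|H\|^2+\int_{s_j}^{s_j+2}\|H\|^2_{H^1_f}\,ds\le Ce_j^2 .
\end{equation}
Let $Z=H-e^{(s-s_j)L_f}H(s_j)$. Since the curvature is bounded, $|Z|\le C\epsilon_1$. Pairing the equation for $Z$ with $Z$ gives
\[
\tfrac{d}{ds}\|Z\|^2\le C\|Z\|^2+C\epsilon_1\Big(\|H\|^2_{H^1_f}+\int|\mathcal R|e^{-f}\Big).
\]
Therefore
\begin{equation}\label{eq:linear}
\|H(s_{j+1})-e^{L_f}H(s_j)\|\le C\epsilon_1^{1/2}e_j .
\end{equation}

\subsection{Correcting the gauge and the scale}
Let $(Z_i)$ be an orthonormal basis of the sum of the nonnegative eigenspaces of $L_f$. There is $\lambda_*>0$ with $L_f\le-\lambda_*$ on the orthogonal complement. By strict stability, Proposition \ref{prop:gauge} and $\Ric=g-\nabla^2f$, each $Z_i$ is a multiple of $g$ plus the Lie derivative of $g$ along a tame vector field. So we can choose $b_i\in\mathbb R$ and compactly supported fields $V_i$ with
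\[
\|Z_i-b_ig-\cL_{V_i}g\|\le\delta .
\]
Put $y_i=\langle H(s_{j+1}),Z_i\rangle$. Then $|y|\le Ce_j\le C\epsilon_1$, with $C$ independent of $\delta$. Let $\Theta$ be the time-one flow on $N$ of $-\sum y_i\Phi_{s_{j+1}}^*V_i$, and define
\[
G_{j+1}=\Big(1-\sum y_ib_i\Big)\Theta^*G(t_{j+1}).
\]
By \eqref{eq:smooth} and interpolation, $|\tilde h|+|\nabla\tilde h|\le C\epsilon_1^{1/2}$ at time $s_{j+1}$. So the correction changes $h$ by at most $C_\delta e_j$ pointwise. It changes $H$ by $-\sum y_iZ_i$, up to an error of norm at most $(C\delta+C_\delta\epsilon_1^{1/2})e_j$. Combining this with \eqref{eq:linear}, we get
\[
e_{j+1}\le\Big(\max(e^{-\lambda_*},e^{-2})+C\delta+C_\delta\epsilon_1^{1/2}\Big)e_j\le\vartheta e_j
\]
for a fixed $\vartheta<1$, once $\delta$ and then $\epsilon_1$ are small.

\subsection{The uniform bound}
To continue the induction we need $|G_{j+1}-\bar G(t_{j+1})|\le\epsilon_1$. Let
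\[
\Psi=2-\chi\,\frac{A}{A+\tau\circ\Phi_s}\in[1,2].
\]
On $\{r\le2\}$, $\Psi$ is an increasing concave function of $\tau\circ\Phi_s$. Since $\nabla f(\tau)=2c\varphi$ and $|\nabla^2\tau|\le C$, on this set
\[
(\partial_t-G^{ab}\bar\nabla_a\bar\nabla_b)\Psi\ge\frac{1}{2|t|}\,\frac{A\,(2c\varphi-C)}{(A+\tau)^2}\circ\Phi_s .
\]
Fix $A$ large, and then $\tau_1$ large. The right-hand side then exceeds $C_0|\overline{\Rm}|\Psi$ outside the core $\{\tau\circ\Phi_s\le\tau_1\}$. Outside $\{r\le2\}$, the curvature and the derivatives of $\Psi$ are bounded. So \eqref{eq:w} gives
\[
\frac d{dt}\max_N\frac w\Psi\le C+\frac C{|t|}\sup_{\rm core}w .
\]
Interpolating between \eqref{eq:energy} and the gradient bound in \eqref{eq:smooth}, in real dimension $2n$, gives
\[
\sup_{\rm core}w\le C(s-s_j)^{-n/(n+1)}e_j^{2/(n+1)}.
\]
This is integrable in $s$. Hence $\max w/\Psi$ increases by at most $Ce_j^{2/(n+1)}$ from one step to the next, including the correction. Since $e_j\le C\vartheta^j(\epsilon+|t_0|)$, the total increase is at most $C(\epsilon+|t_0|)^{2/(n+1)}$. For small $\epsilon$ and $|t_0|$, we therefore have $w\le\epsilon_1^2$ at the start of every step, and the induction continues.

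\subsection{Conclusion}
Up to diffeomorphisms, the $j$-th flow is a piece of the Ricci flow of $G_0$, starting at some time $T_j$ and parabolically rescaled by a factor $\sigma_j$. Since $\sum e_j<\infty$, the $\sigma_j$ converge to a positive limit. Also $T_{j+1}-T_j=(t_{j+1}-t_j)/\sigma_j$. So $T_j$ increases to some $T<\infty$, and $\sigma_j(T-T_j)/|t_j|\to1$.

The intervals $s\in[s_j+\frac12,s_j+2]$ cover all times close to $T$. On them, \eqref{eq:smooth} gives $|\Rm|\le C/|t|$. By \eqref{eq:smooth} and \eqref{eq:energy}, $\tilde h\to0$ smoothly on compact subsets of $M$. This is the asserted convergence. Since $g$ is not flat, $T$ is the singular time. \qed

\appendix
\section{Connection, curvature and Weitzenb\"ock formulas}\label{app}

We have $\nabla\tau=E+\bar E$ and $\I\partial\dbar\tau=\varphi\varpi+\varphi\varphi'\,\I\theta\wedge\bar\theta$. Hence
\begin{equation}\label{eq:nablaE}
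\nabla_{\bar i}E=0,\qquad\nabla_aE=Fe_a,\qquad\nabla_0E=\varphi'e_0=(F+\tau F')e_0 .
\end{equation}
Our sign convention is $\Ric_{i\bar j}=R_{i\bar jp\bar p}$. Up to symmetries, the nonzero curvatures of the Calabi ansatz are
\[
R_{0\bar00\bar0}=-\varphi'',\qquad R_{0\bar0a\bar b}=-F'\delta_{ab},\qquad R_{a\bar ba'\bar b'}=\frac{R^B_{a\bar ba'\bar b'}-F(\delta_{ab}\delta_{a'b'}+\delta_{ab'}\delta_{a'b})}\tau .
\]
The curvature acts by $R(h)_{i\bar j}=R_{i\bar jp\bar q}h_{q\bar p}$ and $R(h)_{ij}=-R_{i\bar pj\bar q}h_{pq}$. Therefore
\begin{equation}\label{eq:Rh}
\begin{gathered}
R(h)_{00}=\varphi''h_{00},\qquad R(h)_{0a}=2F'h_{0a},\qquad R(h)_{ab}=\tau^{-1}(R_B+2F)h_{ab},\\
R(h)_{0\bar a}=-F'h_{0\bar a},\qquad R(h)_{a\bar b}=\tau^{-1}(R_B-F)h_{a\bar b}\quad\text{if }h_{0\bar0}=h_{a\bar a}=0 .
\end{gathered}
\end{equation}

The commutator $[\nabla_i,\nabla_{\bar i}]$ acts as $-\Ric$ on each holomorphic index and as $\Ric$ on each antiholomorphic index. The operator $c(\nabla_{E-\bar E}-\cL_{E-\bar E})$ acts in the same way with $\nabla^2f$ in place of $\Ric$. By the soliton equation, in type $(p,q)$ and degree $\ell$,
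\begin{equation}\label{eq:W1}
-\Delta_f=\Box'+\Box'',\qquad\Box'-\Box''=c\ell-p+q .
\end{equation}
Since $\dbar_f^*=\dbar^*+c\,\iota_{\bar E}$ and $E$ is holomorphic, the weighted Dolbeault Laplacians on forms are
\[
\Delta_{\dbar,f}=\Delta_{\dbar}+c\,\cL_{\bar E},\qquad \Delta_{\partial,f}=\Delta_{\dbar,f}+c\ell .
\]
Both commute with $\partial,\dbar,\partial_f^*,\dbar_f^*$. In the Bochner--Kodaira formula, the weight replaces $\Ric$ by $\Ric+\nabla^2f=g$ (compare \cite{HM,NO2,LT}). This gives
\begin{equation}\label{eq:W2}
\begin{gathered}
\Delta_{\dbar,f}=\Box''+q\ \text{ on }(0,q)\text{-forms},\qquad\Delta_{\dbar,f}=\cA+1\ \text{ on }(1,1)\text{-forms},\\
\Delta_{\dbar,f}=\Box''\ \text{ and }\ \Delta_{\partial,f}=\Box'+p\ \text{ on }(p,0)\text{-forms}.
\end{gathered}
\end{equation}
A symmetric tensor of type $(2,0)$ can be viewed as a $\Lambda^{1,0}$-valued $(1,0)$-form. On such tensors,
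\begin{equation}\label{eq:W3}
0\le\Delta_{\partial,f}=\Box'+1-R=\cA+c\ell-1 .
\end{equation}

On $B$, the Ricci form is $n\varpi$ and the twisting bundle has curvature $\ell\varpi$. The same formulas give
\begin{equation}\label{eq:WB}
\begin{aligned}
\Box'_B-\Box''_B&=m\ell-(p-q)n&&\text{in type }(p,q),\\
\Delta_\partial-\Delta_{\dbar}&=(m-p-q)\ell&&\text{on }(p,q)\text{-forms},\\
\Delta_{\dbar}&=\Box''_B+n+\ell&&\text{on }(0,1)\text{-forms},\\
\Delta_{\dbar}&=\cA_B+n+\ell&&\text{on }(1,1)\text{-forms},\\
\Delta_\partial&=\Box'_B+n-\ell&&\text{on }(1,0)\text{-forms},\\
\Delta_\partial&=\Box'_B+n-\ell-R_B&&\text{on symmetric tensors of type }(2,0).
\end{aligned}
\end{equation}

\end{document}
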